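\documentclass[11pt, oneside]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\Gm}{{\mathbb G}_m}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tube}{Tube}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Fr}{Fr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\title{Weak weak approximation for Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

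\begin{document}

\begin{abstract}
We show that there are Calabi--Yau threefolds over $\Q$ that satisfy weak approximation outside a finite set of places. The examples are Borcea--Voisin threefolds, and they are Zariski dense in a complete eight-dimensional family. We deduce this from an approximation theorem that holds for all the quadratic twists of a K3 surface with one and the same exceptional set. The proof relies on the dynamics of translations along transverse elliptic fibrations.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivations and results}
A smooth projective variety $X$ over $\Q$ satisfies \emph{weak weak approximation} if $X(\Q)$ is dense in $\prod_{v\notin\Sigma}X(\Q_v)$ for some finite set of places $\Sigma$. This implies the Hilbert property~\cite[\S3.5]{Ser}, and it forces $X_{\overline\Q}$ to be simply connected~\cite{Min}. A conjecture of Colliot-Th\'el\`ene predicts it for all rationally connected varieties with a rational point. The next varieties to consider are the simply connected ones with trivial canonical bundle. For K3 surfaces with a rational point, the property would follow from Skorobogatov's conjecture on the Brauer--Manin obstruction; see~\cite[\S2]{Wit} for both conjectures.

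The literature on K3 surfaces contains two kinds of results in this direction. Density in $X(\Q_p)$ for one prime at a time was obtained in examples by Swinnerton-Dyer~\cite{SD} and Pannekoek~\cite{Pan}, and very recently at all but finitely many primes, on split Kummer surfaces, by Konstantinou--Navone--Spencer~\cite{KNS}. The Hilbert property was proved for the Fermat quartic by Corvaja--Zannier~\cite{CZ17}, and after a field extension for all doubly elliptic K3 surfaces by Gvirtz-Chen--Mezzedimi~\cite{GCM}. For Calabi--Yau threefolds, potential Zariski density is known in special families (see e.g.~\cite{BHPT}). As far as we know, it has been open whether any Calabi--Yau threefold over $\Q$ satisfies weak weak approximation. We show that many do.

Let $C\subset\PP^2$ be the nodal cubic $F=xyz+x^3-y^3=0$. We identify its smooth locus with $\Gm$ by $u\mapsto(u:u^2:u^3-1)$, and put
\[
\TT=\{(u_1,\dots,u_9)\in\Gm^9 : u_1\cdots u_6=u_7u_8u_9=1\}\cong\Gm^7 .
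\]
For $u\in\TT$, the first six points are cut out on $C$ by a conic $Q$, and the last three by a line $L$. We use the same letters for their equations. For general $u$, the double plane $w^2=FLQ$ has a K3 surface $S$ as its minimal resolution, with covering involution $\iota$. If $E$ is an elliptic curve, blowing up the singular locus of $(S\times E)/(\iota,-1)$ gives a smooth, projective, simply connected threefold $X_{u,E}$ with trivial canonical bundle~\cite{Bor,Voi}.

\begin{thma}\label{thm:A}
There is a dense Zariski open subset $U\subset\TT$ such that, for every $u\in U(\Q)$ and every elliptic curve $E$ over $\Q$, the Calabi--Yau threefold $X_{u,E}$ satisfies weak weak approximation.
\end{thma}

In particular, these threefolds have the Hilbert property. By~\cite{Voi}, they have $(h^{1,1},h^{2,1})=(26,8)$. Since $X_{u,E}$ has only countably many fibrations, and $S$ only countably many double plane models, it determines the eight parameters $(u,E)$ up to countably many choices. Our examples are therefore Zariski dense in a component of the moduli space.

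The threefold $X_{u,E}$ is fibered in the quadratic twists $S^d\colon w^2=d\,FLQ$. Theorem~\ref{thm:A} is a consequence of the following uniform statement.

\begin{thma}\label{thm:B}
For every $u\in U(\Q)$, there is a finite set of primes $\Sigma$ such that $S^d(\Q)$ is dense in $\prod_{p\notin\Sigma}S^d(\Q_p)$ for every $d\in\Q^\times$.
\end{thma}

The point is that $\Sigma$ does not depend on $d$, so the primes of bad reduction created by twisting have to be treated too. We say nothing about the real place or the primes in $\Sigma$. The proof uses that the residue fields are prime fields, and it does not extend as it stands to other number fields.

\subsection{Strategy of the proof}
The involution $\iota$ fixes three rational curves, and commutes with a large group $\Gamma$ of automorphisms. This group contains translations of rank $7$ along several elliptic fibrations. It acts on every twist, and every twist contains a section $P\cong\PP^1_\Q$. We spread the rational points of $P$ in three steps.
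\begin{enumerate}
\item Modulo a large prime $p\nmid d$, the group $\Gamma$ is transitive away from $\Fix(\iota)$ (Proposition~\ref{prop:transitive}).
\item For large $p$ and all $d$, the set $\Gamma\cdot P(\Q_p)$ is dense in $S^d(\Q_p)$ (Proposition~\ref{prop:local}). In the $p$-adic tubes around a fixed curve, this holds for several primes at once (Proposition~\ref{prop:tubes}).
\item The tubes are invariant, so automorphisms cannot move a point out of them. For that we use fiberwise multiplications, which blow up a point of a tube at one prime and hardly move a given point at the others (Lemma~\ref{lem:escape}). This makes the primes independent.
\end{enumerate}

The first step follows the scheme devised by Bourgain--Gamburd--Sarnak for the Markoff surface~\cite{BGS}; its analogue for K3 surfaces was studied in~\cite{FLST}. We need an elliptic version of the Stepanov-type bounds for multiplicative subgroups from~\cite{HBK,CZ13}, and we exploit the large rank as Gupta--Murty~\cite{GM} and Hall--Voloch~\cite{HV} do. In the second step, we play two transverse fibrations against each other, as in~\cite{SD,CD}. This requires a bound on tangencies between sections in characteristic $p$, for which we use a function closely related to Voloch's $p$-descent map~\cite{Vol,UV}. Fiberwise multiplications are a classical source of rational points, see~\cite{BT}.

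\subsection{Organization of the paper}
Section~\ref{sec:prelim} describes the surfaces and their automorphisms. The three steps occupy Sections~\ref{sec:modp}, \ref{sec:local} and~\ref{sec:proof}, and the theorems are deduced at the end of Section~\ref{sec:proof}. Two counting estimates are proved in Appendix~\ref{apx}.

\section{Preliminaries}\label{sec:prelim}
Until Section~\ref{sec:models}, the parameter $u$ is the generic point of $\TT$. Thus $L$ and $Q$ are a generic line and a generic conic. We refer to~\cite{SS} for elliptic surfaces.

\subsection{The surfaces}
\subsubsection{The elliptic fibration}
Blowing up $u_1,\dots,u_9$ gives a rational elliptic surface $R$, fibered by $t=F/(LQ)$. The exceptional curves $P_1,\dots,P_9$ are disjoint sections. We take $P=P_9$ as zero section, and let $\Lambda$ be the group generated by the $P_i$. Specialization to the fiber $C$ maps $P_i$ to $u_i/u_9$, so $P_1,\dots,P_5,P_7,P_8$ are independent. By the Shioda--Tate formula, $\Lambda$ has rank $7$ and $L\cup Q$ is the only reducible fiber. The Euler numbers of the fibers over $t\neq0,\infty$ add up to $9$, so at least one of them has type $I_1$.

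Let $o$ be the node of $C$, and let $Y$ be the blow-up of $R$ at $o$ and at the two points of $L\cap Q$. On $Y$, the curves $C,L,Q$ are disjoint, smooth and rational, with self-intersection $-4$. The surface $S$ is the double cover of $Y$ branched along them. We keep the names $C,L,Q,P_i$ for the corresponding curves on $S$, so that $\Fix(\iota)=C\sqcup L\sqcup Q$.

The function $s=\sqrt t$ defines an elliptic fibration $\pi\colon S\to\PP^1$, whose fibers we denote by $F_a$. The fiber $F_0\supset C$ has type $I_2$. The fiber $F_\infty$ has type $I_4$, with $L$ and $Q$ as opposite components. All other fibers are integral. The formula for the canonical height $h$ gives the following.

\begin{fact}\label{fact:heights}
Every nonzero section of $\pi$ has height at least $4-\frac12-1=\frac52$, and $h(P_8)=4$. Two distinct sections $\sigma,\sigma'$ meet in at most $h(\sigma-\sigma')/2$ points.
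\end{fact}

\subsubsection{Automorphisms}
The group $\Lambda$ acts on $S$ by translations. It preserves $C$, and translation by $P_1$ exchanges $L$ and $Q$. Let $r$ be the fiberwise inversion; it fixes $P$ pointwise and preserves $C$.

The lines through $o$ define another genus one fibration on $S$. The curves $C$ and $L$ are sections of it, and their difference has order two. Let $j$ be the translation by this difference. It exchanges $C$ and $L$. On a general line through $o$, it induces the involution that exchanges the point of $L$ with the residual point of $C$, and also exchanges the two points of $Q$.

The group $G=\langle\Lambda,r,j\rangle$ commutes with $\iota$, preserves the $2$-form of $S$ up to sign, and permutes $C,L,Q$ transitively. Let $\Gamma\subset G$ be the stabilizer of $C$, and let $\Gamma_0\subset\Gamma$ be the subgroup preserving all three curves.

\begin{lem}\label{lem:dense}
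The group $\Gamma_0$ acts on each of $C,L,Q$ through a Zariski dense subgroup of $\PGL_2$.
\end{lem}
\begin{proof}
Let $\tau\in\Gamma_0$ be the translation by $P_8$. On $C$, it fixes the two branches at $o$, with multiplier $u_8/u_9$. On $L$, it fixes the two points of $L\cap Q$, and its multiplier is their cross-ratio with $u_8,u_9$. Neither multiplier is a root of unity. So $\tau$ and $j\tau j$ act on $C$ with infinite order. They have no common fixed point there, because the lines from $o$ to $L\cap Q$ are not tangent to a branch of $C$ at $o$. They therefore generate a Zariski dense subgroup. The statement for $L$ and $Q$ follows by conjugation.
\end{proof}

In particular, $\Gamma$ does not preserve the fibration $\pi$, since it would then preserve the two singular points of $F_0$. We fix $\gamma\in\Gamma$ such that
\[
\pi'=\pi\circ\gamma
\]
has positive degree $\delta$ on the fibers of $\pi$.

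\subsection{Invariant subsets}
\begin{lem}\label{lem:generic}
Over $\overline{\Q(\TT)}$, every smooth point of a fiber of $\pi$ has an infinite $\Lambda$-orbit, and every $\Gamma$-orbit in $S\setminus\Fix(\iota)$ meets a smooth fiber.
\end{lem}
\begin{proof}
For $F_0$ and $F_\infty$, the first assertion follows from the multipliers of $\tau$. Any other fiber is an integral plane cubic through the nine points. Suppose that all $u_i-u_9$ are torsion on this cubic. Then so is $\mathcal O(1)-3u_9$, because $\mathcal O(3)=\sum u_i$. Up to projective equivalence, the nine points are then defined over a field of transcendence degree at most one. But they determine the pencil, hence $C$ and $u$ up to finitely many choices. This contradicts $\dim\TT=7$.

Let $W$ be the set of points whose $\Gamma$-orbit stays in the singular fibers. It is closed and invariant, so $\Gamma$ permutes its finitely many components. No component is a whole fiber, as $\Gamma$ does not preserve $\pi$. The components of $F_0$ and $F_\infty$ other than $C,L,Q$ meet $\Fix(\iota)$ in nonempty finite sets, so they are excluded by Lemma~\ref{lem:dense}. Hence $W\setminus\Fix(\iota)$ is finite. If $x$ belongs to it, then $x$ has a finite $G$-orbit. By the first assertion, both $x$ and $jx$ are singular points of fibers. Their images in the plane are thus critical points of $t$ outside $C\cup L\cup Q$. We show that this is impossible.

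Consider the triples $(x,L,Q)$ in which $x$ is such a critical point. The condition says that a multiple of $Q$ has the same $1$-jet as $F/L$ at $x$. These triples form an open subset of an affine bundle over the pairs $(x,L)$, hence an irreducible variety of dimension $7$. It suffices to show that $jx$ is not critical for a general triple. On the line through $o$ and $x$, choose a coordinate $w$ such that $j$ is $w\mapsto-w$, and $C,L,Q,o$ are at $1,-1,\pm a,\nu$. Then
\[
\frac{d\log t}{dw}=\frac{2}{w-\nu}+\frac{2}{w^2-1}-\frac{2w}{w^2-a^2}.
\]
For general $(w,\nu)$, we can choose $a$ so that this vanishes. These data come from a triple, since the derivative of $Q$ transverse to the line is unconstrained. If $-w$ were also critical, the even part $2\nu/(w^2-\nu^2)+2/(w^2-1)$ would vanish, and in general it does not.
\end{proof}

\subsection{Integral models and twists}\label{sec:models}
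The above constructions spread out over a dense open subscheme $\mathcal U\subset\TT_\Z$. We may assume that $S$ and $Y$ are smooth over $\mathcal U$, and that the fiber types, the height pairing and $\delta$ are constant. We also require that $\tau$ and $j\tau j$ have no common fixed point on $C$, and that their multipliers are not twelfth roots of unity. For rational $u$, these multipliers have degree at most two over $\Q$, so Lemma~\ref{lem:dense} remains true. We will shrink $\mathcal U$ once more in Section~\ref{sec:growth}, and then set $U=\mathcal U_\Q$. Given $u\in U(\Q)$, a prime is called \emph{large} if it exceeds a bound depending only on $u$.

The twist $S^d$ is a double cover of $Y$, with an elliptic fibration $\pi$ given by $t=ds^2$. The group $G$ and the curves $C,L,Q,P_i$ are defined over $\Q$ on every twist, and $P\cong\PP^1_\Q$.

Let $p$ be large. For $D\in\{C,L,Q\}$, let $\Tube_p(D)\subset S^d(\Q_p)$ be the set of points whose image in $Y(\Z_p)$ reduces into $D$. It is open and closed. If $v_p(d)$ is odd, the three tubes cover $S^d(\Q_p)$, because $d$ times a unit is not a square. If $v_p(d)$ is even, we may assume that $d$ is a unit. Then $S^d$ has a smooth reduction $\overline S$, and the tubes consist of the points that reduce into $\Fix(\iota)$.

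Since $G$ acts on the model of $S$ over $\Z_p$, it acts on $S^d(\Q_p)\subset S(\Q_p(\sqrt d))$ by isometries. We will use the following consequence.

\begin{fact}\label{fact:isometry}
In a finite product of spaces $S^d(\Q_p)$ with $p$ large, the closures of two $\Gamma$-orbits are equal or disjoint.
\end{fact}

\section{Transitivity modulo $p$}\label{sec:modp}
\subsection{Overview}
This section concerns the primes at which the twist has good reduction.

\begin{prop}\label{prop:transitive}
After shrinking $\mathcal U$, the following holds for every $u\in U(\Q)$. If $p$ is large and $d\in\Z_p^\times$, then $\Gamma$ acts transitively on $\overline S(\F_p)\setminus\Fix(\iota)$.
\end{prop}

We show that every orbit meets almost all fibers of $\pi$ (Section~\ref{sec:growth}), and that a positive proportion of the fibers are single $\Lambda$-orbits (Section~\ref{sec:sieve}). In this section, implied constants depend only on $\delta$ and the height pairing, and so not on $u$, $d$ or $p$. We assume $p>\delta$.

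\subsection{Counting lemmas}
For a smooth fiber $F_a$ over $\F_p$, let $\Lambda_a\subset F_a(\F_p)$ be the image of $\Lambda$.

\begin{lem}\label{lem:small}
The number of smooth fibers with $|\Lambda_a|\le m$ is $O(m^{9/7})$.
\end{lem}
\begin{proof}
Choose $2m$ distinct elements of $\Lambda$ of height $O(m^{2/7})$. If $|\Lambda_a|\le m$, at least $m$ pairs of them meet in $F_a$. There are $O(m^2)$ pairs, and each pair meets $O(m^{2/7})$ times by Fact~\ref{fact:heights}.
\end{proof}

The next estimate is proved in Appendix~\ref{apx:incidence}.

\begin{lem}\label{lem:incidence}
Let $E_1,E_2$ be elliptic curves over $\F_p$. Let $Z\subset E_1\times E_2$ be a smooth curve over $\F_p$, numerically equivalent to $\delta(E_1\times0+0\times E_2)$. Let $K_i\subset E_i(\F_p)$ be cosets of subgroups, with $m\le|K_i|\le2m$. Then
\[
|Z\cap(K_1\times K_2)|\le\frac{|K_1||K_2|}{p}+O(m^{2/3}).
\]
\end{lem}

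\begin{lem}\label{lem:L2}
Let $K_1,\dots,K_k$ be cosets of subgroups of $\F_p$-points in distinct smooth fibers of $\pi$, with $m\le|K_i|\le2m$. Let $\nu$ be the image under $\pi'$ of the average of their uniform probability measures. Then
\[
\sum_{b\in\PP^1(\F_p)}\nu(b)^2\le\frac1p+O\Big(m^{-4/3}+\frac1{km}\Big).
\]
\end{lem}
\begin{proof}
A fiber of $\pi'$ is reduced, and has at most four singular points and four components. Each component has genus at most one, and degree at most $\delta<p$ under $\pi$. By the Riemann--Hurwitz formula, this fiber is transverse to all but $O(1)$ fibers of $\pi$. So each point of $\PP^1$ is a branch value of $\pi'|_{F_a}$ for only $O(1)$ smooth fibers $F_a$.

Given $a$, the branch loci of $\pi'|_{F_a}$ and $\pi'|_{F_{a'}}$ are therefore disjoint for all but $O(1)$ values $a'$. When they are disjoint, the curve $\{\pi'(x)=\pi'(x')\}\subset F_a\times F_{a'}$ is smooth and Lemma~\ref{lem:incidence} applies. The sum to be estimated is the average, over all $(i,i')$, of the probability that $\pi'(x)=\pi'(x')$ for $(x,x')\in K_i\times K_{i'}$. This probability is at most $1/p+O(m^{-4/3})$, except for $O(k)$ pairs, where it is at most $\delta/m$.
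\end{proof}

\subsection{Growth of orbits}\label{sec:growth}
\begin{claim}\label{claim:growth}
There is a constant $n_0$ with the following property. If $\mathcal O\subset\overline S(\F_p)$ is a $\Gamma$-orbit and $n=|\pi(\mathcal O)|\ge n_0$, then $n\ge p-O(p^{26/27})$.
\end{claim}
\begin{proof}
Since $\gamma\mathcal O=\mathcal O$, we also have $|\pi'(\mathcal O)|=n$. By Lemma~\ref{lem:small}, at least $n/2$ of the fibers that meet $\mathcal O$ are smooth with $|\Lambda_a|\gg n^{7/9}$. In each of them, $\mathcal O$ contains a coset of $\Lambda_a$, which has at most $\delta n$ elements. Among these cosets we find $k\gg n/\log n$ with sizes in one interval $[m,2m]$, where $m\gg n^{7/9}$. The associated measure $\nu$ is supported on $\pi'(\mathcal O)$. Lemma~\ref{lem:L2} and the Cauchy--Schwarz inequality give
\[
\frac1n\le\frac1p+O(n^{-28/27}).
\]
If $n_0$ is large enough, this implies $n\ge p/2$, and then the claim.
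\end{proof}

We now shrink $\mathcal U$. Let $N=(\delta n_0)!$. In the family over $\mathcal U$, let $B$ be the closed set formed by the singular fibers of $\pi$ and the fibers on which all the sections $NP_i$ vanish. Over the generic point, Lemma~\ref{lem:generic} shows that the intersection of the sets $g^{-1}B$, for $g\in\Gamma$, is $\Fix(\iota)$. Finitely many $g$ suffice by Noetherianity. The equality therefore holds over a dense open subscheme, which we take as our new $\mathcal U$. This geometric condition is not affected by twisting.

For $u\in U(\Q)$ and large $p$, every orbit $\mathcal O$ outside $\Fix(\iota)$ now meets a smooth fiber with $|\Lambda_a|>\delta n_0$. Hence $|\pi'(\mathcal O)|\ge n_0$, and Claim~\ref{claim:growth} gives
\begin{equation}\label{eq:almost-all}
|\pi(\mathcal O)|\ge p-O(p^{26/27}).
\end{equation}

\subsection{Transitive fibers}\label{sec:sieve}
\begin{lem}\label{lem:sieve}
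For large $p$, at least $p/13$ smooth fibers satisfy $\Lambda_a=F_a(\F_p)$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:small}, the index of $\Lambda_a$ exceeds $p^{0.23}$ for only $O(p^{0.99})$ fibers. We fix a prime $\ell\le p^{0.23}$ and count the fibers for which $\ell$ divides the index. Let $A_a=\{x\in F_a(\overline\F_p):\ell x=P_8(a)\}$. This is an affine plane over $\F_\ell$.

We claim that the geometric monodromy group of these planes is $\F_\ell^2\rtimes\SL_2(\F_\ell)$. Its linear part contains a transvection, because there is a fiber of type $I_1$. It has no invariant line. For $\ell=2$, such a line would give a torsion section, contrary to Fact~\ref{fact:heights}. For odd $\ell$, the modular invariant would factor through $X_0(\ell)$ and have a pole of order divisible by $\ell$, whereas its poles have orders $1$, $2$ and $4$. So the linear part is $\SL_2(\F_\ell)$. If there were no nontrivial translations, the vanishing of $H^1(\SL_2(\F_\ell),\F_\ell^2)$ would give a fixed point. Then $P_8$ would be divisible by $\ell$, again contrary to Fact~\ref{fact:heights}. This proves the claim.

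It follows that the pairs $(a,\phi)$, where $\phi\colon A_a\to\F_\ell$ is a nonconstant affine function, form a geometrically irreducible curve over $\F_p$. It is a tame cover of the line of degree less than $\ell^3$, with at most $24$ branch points. By Weil's bound, it has at most $p+O(\ell^3\sqrt p)$ rational points.

Suppose that $\ell$ divides the index of $\Lambda_a$. Then a nonzero linear form on $F_a(\F_p)/\ell$ kills $P_8(a)$. The map $\ell x\mapsto\Fr(x)-x$ identifies $F_a(\F_p)/\ell$ with the Frobenius coinvariants of $F_a[\ell]$. We obtain a nonzero invariant linear form $\lambda$ on $F_a[\ell]$ with $\lambda(\Fr(x)-x)=0$ for $x\in A_a$. The $\ell(\ell-1)$ affine functions whose linear part is a nonzero multiple of $\lambda$ are then Frobenius invariant. So there are at most $p/(\ell(\ell-1))+O(\ell\sqrt p)$ such fibers.

Since $\sum_{n\ge2}1/(n(n-1))=1$ and $4$ is not prime, summing over $\ell$ gives at most $\frac{11}{12}p+O(p^{0.96})$.
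\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transitive}]
By~\eqref{eq:almost-all} and Lemma~\ref{lem:sieve}, any two orbits outside $\Fix(\iota)$ meet a common fiber on which $\Lambda$ is transitive.
\end{proof}

\section{Density of the translates of a section}\label{sec:local}
\subsection{Overview}
From now on, $u\in U(\Q)$ is fixed and $d\in\Q^\times$ is arbitrary.

\begin{prop}\label{prop:local}
For every large prime $p$, the set $\Gamma\cdot P(\Q_p)$ is dense in $S^d(\Q_p)$.
\end{prop}

We treat the tubes in Section~\ref{sec:tubes}, and their complement in Section~\ref{sec:outside}.

\subsection{The tubes}\label{sec:tubes}
\begin{prop}\label{prop:tubes}
Let $T$ be a finite set of large primes, and let $D\in\{C,L\}$. Then the closure of $\Gamma\cdot\prod_{p\in T}P(\Q_p)$ contains $\prod_{p\in T}\Tube_p(D)$.
\end{prop}

We work on $Y$, where $P$ meets $D$ transversally at one point $c$.

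\begin{claim}\label{claim:unipotent}
Let $y\in Y(\Z_p)$ reduce into $D$. Suppose that $g\in\Gamma_0$ acts on $D_{\F_p}$ as a nontrivial unipotent element that fixes the reduction of neither $y$ nor $c$. Then, for every $k\geq1$, the set of integers $m$ such that $g^my$ lies on $P$ modulo $p^k$ contains a residue class modulo $p^k$.
\end{claim}
\begin{proof}
Let $\mathcal N\cong\mathcal O(-4)$ be the normal bundle of $D$ in $Y$. The square of the $2$-form of $S$ identifies $\mathcal N$ with $K_D^{\otimes2}$, equivariantly for $\Gamma_0$. We have $T_D\otimes\mathcal N^\vee\cong\mathcal O(6)$, and $H^1(\mathcal O(6))=0$. So the first infinitesimal neighborhood of $D$ is isomorphic, over $\Z_p$, to that of the zero section of $\mathcal N$. On this neighborhood, $g$ differs from the natural lift of $g|_D$ by a section of $\mathcal O(6)$.

Choose an affine coordinate $\xi$ on $D$ that vanishes at $c$, and in which $g$ reduces to $\xi\mapsto\xi+1$. Let $\eta$ be the fiber coordinate on $\mathcal N$ given by $d\xi^2$. Modulo the ideal $(p,\eta)^2$, we get
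\[
g(\xi,\eta)\equiv\big(\xi+1+pA(\xi)+\eta B(\xi),\ \eta\big),
\]
where $A$ and $B$ are polynomials of degrees at most $2$ and $6$. Their sums over $\xi+\F_p$ vanish for $p>7$. Hence
\begin{equation}\label{eq:gp}
g^p(\xi,\eta)\equiv(\xi+p,\eta)\mod(p,\eta)^2.
\end{equation}
After applying a power of $g$, we may assume that $y$ lies in the residue disc of $c$. Extend $\xi,\eta$ to coordinates on this disc, and identify it with $\Z_p^2$ by $(\xi/p,\eta/p)$. We claim that, for all $k\ge1$,
\[
g^{p^k}=\mathrm{id}+p^{k-1}(1,0)+p^k\Psi_k,
\]
where $\Psi_k$ is a pair of restricted power series over $\Z_p$, and $\Psi_k$ modulo $p$ is invariant under $g^{p^k}$. For $k=1$, this follows from~\eqref{eq:gp}, as $\Psi_1$ modulo $p$ depends only on the second coordinate. Iterating $p$ times gives the formula for $k+1$, because the sum of the $p$ translates of $\Psi_k$ is divisible by $p$. For $k\ge2$, invariance is automatic.

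By transversality, $P$ is the graph of a restricted power series over $\Z_p$ in the second coordinate. The map $g^{p^k}$ thus increases the equation of $P$ by $p^{k-1}$ modulo $p^k$. We can now choose the $p$-adic digits of $m$ one at a time.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tubes}]
A finitely generated Zariski dense subgroup of $\SL_2(\Q)$ surjects onto $\SL_2(\Z/n\Z)$ for all $n$ prime to some fixed integer~\cite{MVW}. By Lemma~\ref{lem:dense}, the commutator subgroup of the image of $\Gamma_0$ in $\mathrm{Aut}(D)=\PGL_2(\Q)$ contains the image of such a group. Given $z\in\prod_{p\in T}\Tube_p(D)$, we can therefore find a single $g\in\Gamma_0$ that satisfies the hypothesis of Claim~\ref{claim:unipotent} at all $p\in T$.

The curve $P\subset S^d$ is the full preimage of $P\subset Y$. By the Chinese remainder theorem and compactness, the orbit closure of $z$ meets $\prod_{p\in T}P(\Q_p)$. We conclude with Fact~\ref{fact:isometry}.
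\end{proof}

\subsection{Transverse shears}\label{sec:outside}
We call $t_0\in\F_p$ \emph{shearing} if the fiber of $R_{\F_p}$ over $t_0$ is smooth, and some element of $\Lambda$ meets $P$ transversally in this fiber. The following estimate is proved in Appendix~\ref{apx:shear}. It matters that $1/3<1/2$, since a twist only sees the values of $t$ in one square class.

\begin{lem}\label{lem:shear}
At most $p/3+O(1)$ elements of $\F_p$ are not shearing. The implied constant depends only on $u$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $\Omega_p$ be the closure of $\Gamma\cdot P(\Q_p)$. It contains the tubes of $C$ and $L$ by Proposition~\ref{prop:tubes}, and that of $Q$ by translation by $P_1$. We may therefore assume that $d$ is a unit. By Proposition~\ref{prop:transitive}, it suffices to show that $\Omega_p$ contains one residue disc outside the tubes.

Let $I$ be the set of $a\in\F_p^\times$ such that $da^2$ is shearing. By Lemma~\ref{lem:shear}, we have $|I|\ge p/3-O(1)$. Apply Lemma~\ref{lem:L2} to the groups $F_a(\F_p)$ with $a\in I$. By the Cauchy--Schwarz inequality, $\nu$ is within $O(p^{-1/6})$ of the uniform measure in total variation. So there are $\gg p^2$ points $x\in\overline S(\F_p)$ with $\pi(x)\in I$ and $\pi'(x)\in I$. The two fibrations are tangent at only $O(p)$ of them. We choose such a point $x$ at which they are transverse, and let $\Delta$ be its residue disc.

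Some $\sigma\in\Lambda$ has a simple zero at $\pi(x)$ modulo $p$. By Hensel's lemma, it vanishes at a unique lift $a_0\in\Z_p$. We define $b_0$ in the same way for $\pi'$ and $\gamma^{-1}\Lambda\gamma$. Then $(a,b)=(\pi-a_0,\pi'-b_0)$ identifies $\Delta$ isometrically with $(p\Z_p)^2$. On the fiber with coordinate $a$, the section $\sigma$ is an element of absolute value $|a|$ of the formal group, which is isomorphic to $p\Z_p$. So the orbit closure of $(a,b)$ contains
\[
\{a\}\times(b+a\Z_p)\qquad\text{and, symmetrically,}\qquad(a+b\Z_p)\times\{b\}.
\]
It follows that each sphere $\max(|a|,|b|)=\rho$ lies in a single orbit closure.

By Proposition~\ref{prop:transitive}, some curve $gP$ with $g\in\Gamma$ passes through $x$. Its intersection with $\Delta$ is isometric to $p\Z_p$. If $\rho_0$ is its distance to the origin, it meets every sphere of radius $\rho\ge\rho_0$. By Fact~\ref{fact:isometry}, all these spheres lie in $\Omega_p$.

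Finally, the involution $grg^{-1}\in\Gamma$ preserves $\Delta$. Since $p$ is odd, it is a linear reflection in suitable isometric coordinates. It thus moves each point by exactly its distance to $gP$. So it maps the points of norm less than $\rho_0$ into the sphere of radius $\rho_0$, and $\Delta\subset\Omega_p$.
\end{proof}

\section{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:proof}
\subsection{Overview}
So far, we can handle several primes together only inside the tubes. We construct maps that leave a tube at one chosen prime (Section~\ref{sec:escape}), and use them to release the primes one by one (Section~\ref{sec:induction}). We then pass to threefolds (Section~\ref{sec:threefolds}).

\subsection{Leaving a tube}\label{sec:escape}
The curves $C,P,L,P_8$ form a cycle of four $(-2)$-curves on $S^d$, whose components and nodes are defined over $\Q$. This cycle is a split fiber of type $I_4$ of a genus one fibration $\psi\colon S^d\to\PP^1$ over $\Q$. Let $S^\circ$ be the union of the smooth fibers of $\psi$. Fix an ample divisor $H$, of degree $e$ on the fibers. For $k\ge1$, define $\Phi_k\colon S^\circ\to S^\circ$ by
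\[
\Phi_k(x)=x+k\,[ex-H],
\]
where the class $[ex-H]$ is taken in the Jacobian of the fiber through $x$. This is a morphism over $\Q$. The $\Q_q$-points of an elliptic curve form a profinite group, so
\begin{equation}\label{eq:identity}
\lim_{k\to\infty}\Phi_{k!}(x)=x\qquad\text{for every prime $q$ and every $x\in S^\circ(\Q_q)$.}
\end{equation}
The convergence is far from uniform near the point $c=C\cap P$. To see this, we use the Tate curve.

\begin{fact}[{see~\cite[Chapter~VII]{DR}}]\label{fact:tate}
Consider a regular elliptic fibration over $\Q[[z]]$ whose special fiber is split of type $I_4$. Its generic fiber is $\Gm/\mathbf q^\Z$, where $\mathbf q$ has valuation $4$. The components can be numbered cyclically $D_0,\dots,D_3$, in either direction, so that the following holds. For $v\in\Q[[z]]^\times$, the point $z^iv$ specializes to the point with coordinate $v(0)$ in the smooth part of $D_i$, which is a copy of $\Gm$. A point over a finite extension, with valuation strictly between $0$ and $1$, specializes to $D_0\cap D_1$.
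\end{fact}

\begin{lem}\label{lem:escape}
Let $k$ be a positive multiple of $4$, let $y\in P(\Q)$ lie outside $C\cup L$, and let $p$ be a prime. There are points $x_i\in S^\circ(\Q_p)$ with $x_i\to c$ and $\Phi_k(x_i)\to y$.
\end{lem}
\begin{proof}
Take as origin a formal section of $\psi$ through a rational point of $C$ that is not a node of the cycle. Apply Fact~\ref{fact:tate} with $D_0=C$ and $D_1=P$, and put $n=1+ek$. The points of $H$ on the generic fiber add up to some $\beta\in\Q((z))^\times$, and $\Phi_k(\zeta)=\zeta^n\beta^{-k}$. Since $4$ divides $k$, the element $\beta^{-k}$ is congruent modulo $\mathbf q^\Z$ to a unit $v\in\Q[[z]]^\times$.

For $\alpha\in\Q^\times$, consider the extension $\Q((\rho))$ given by $z=\alpha\rho^n$, and the point $\zeta=\rho$. Its valuation is $1/n$, so it defines a formal arc centered at $c$. Its image under $\Phi_k$ is $zv/\alpha$, which specializes to $y$ for a suitable $\alpha$.

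Now resolve the indeterminacies of $\Phi_k$ by blow-ups outside $S^\circ$. The arc lifts, and its center is a rational point that lies over $c$ and is mapped to $y$. The blown-up surface is smooth, so this point is a limit of points of $S^\circ(\Q_p)$.
\end{proof}

\subsection{Releasing the primes}\label{sec:induction}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\Sigma$ be the set of primes that are not large. Let $T$ be a finite set of large primes, and let $\Omega$ be the closure of $S^d(\Q)$ in $\prod_{q\in T}S^d(\Q_q)$. This set is $\Gamma$-invariant. We prove, by induction on the size of $T'\subset T$, that
\begin{equation}\label{eq:induction}
\Omega\supset\prod_{q\in T'}S^d(\Q_q)\times\prod_{q\in T\setminus T'}\Tube_q(C).
\end{equation}
For $T'=\emptyset$, this follows from weak approximation on $P\cong\PP^1_\Q$ and Proposition~\ref{prop:tubes}.

Assume~\eqref{eq:induction}, and let $p\in T\setminus T'$. Write the right-hand side as $V\times\Tube_p(C)$. The set $V$ is open and $\Gamma$-invariant. Let $w\in V$ have all its coordinates in $S^\circ$, and take $k$, $y$ and $x_i$ as in Lemma~\ref{lem:escape}. For large $i$, the point $x_i$ lies in $\Tube_p(C)$, so $(w,x_i)\in\Omega$. The map $\Phi_k$ preserves rational points and is continuous at $(w,x_i)$, so $(\Phi_k(w),\Phi_k(x_i))\in\Omega$.

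Letting $i\to\infty$ gives $(\Phi_k(w),y)\in\Omega$. Then~\eqref{eq:identity} gives $(w,y)\in\Omega$. Such pairs are dense in $V\times P(\Q_p)$, which is therefore contained in $\Omega$. Since $V$ is invariant, Proposition~\ref{prop:local} yields $\Omega\supset V\times S^d(\Q_p)$. This is~\eqref{eq:induction} for $T'\cup\{p\}$. The case $T'=T$ is the theorem.
\end{proof}

\subsection{From twists to threefolds}\label{sec:threefolds}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
Write $E$ as $y^2=f(x)$. The function $x$ induces a morphism $X_{u,E}\to\PP^1$. It is smooth over $\{f\neq0\}\subset\mathbb A^1$, and its fiber over a rational point $x_0$ of this set is $S^{f(x_0)}$.

Let $T$ be a finite set of primes outside $\Sigma$, and let $V_p\subset X_{u,E}(\Q_p)$ be nonempty open sets, for $p\in T$. We may assume that they lie over $\{f\ne0\}$. By smoothness, their images in $\Q_p$ are open, so some $x_0\in\Q$ belongs to all of them. Each $V_p$ then meets $S^{f(x_0)}(\Q_p)$. Theorem~\ref{thm:B} provides a rational point of this fiber that lies in every $V_p$.
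\end{proof}

\appendix
\section{Two applications of Stepanov's method}\label{apx}
\subsection{Proof of Lemma~\ref{lem:incidence}}\label{apx:incidence}
The curve $Z$ is ample. So it is geometrically connected, and so is its preimage under the Lang isogeny. Its genus is $\delta^2+1$. By Weil's bound, every nontrivial character of $(E_1\times E_2)(\F_p)$ sums to $O(\sqrt p)$ over $Z(\F_p)$. Hence
\[
|Z\cap(K_1\times K_2)|=\frac{|K_1||K_2|}{p}+O(\sqrt p),
\]
which proves the lemma if $m\ge p^{3/4}$. From now on, we assume that $m<p^{3/4}$ and that $m$ is large in terms of $\delta$. We work over $\overline\F_p$, and translate $Z$ so that $K_1$ and $K_2$ are subgroups.

\subsubsection*{The auxiliary function}
Let $A=A_1\times A_2$ with $A_i=E_i/K_i$. Let $\varphi\colon E_1\times E_2\to A$ be the quotient map, which is \'etale, and let $g=\varphi|_Z$. We have to bound $|g^{-1}(0)|$. Let $\Theta$ be a translate of $A_1\times0+0\times A_2$ that avoids $0$. Then $\deg g^*\Theta=\delta(|K_1|+|K_2|)\asymp m$.

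Let $\omega_1,\omega_2$ be nonzero invariant forms on $A_1,A_2$, with dual vector fields $\partial_1,\partial_2$. Since $\delta<p$, the form $g^*\omega_1$ is nonzero. Let $K$ be its divisor, of degree $2\delta^2$, and let $\partial$ be the dual derivation of $Z$. It maps $H^0(nK)$ to $H^0((n+2)K)$. Put $\alpha=g^*\omega_2/g^*\omega_1\in H^0(K)$. On $Z\times A$, the derivation
\[
\mathcal D=\partial+\partial_1+\alpha\partial_2
\]
is tangent to the smooth foliation by the curves $Z_a=\{(z,g(z)+a):z\in Z\}$, for $a\in A$.

Put $k=\lfloor\varepsilon m^{1/3}\rfloor$ and $N=\lfloor k^2/7\rfloor$, where $\varepsilon>0$ is small in terms of $\delta$. The space $H^0(Z,NK)\otimes H^0(A,k\Theta)$ has dimension at least $\delta^2Nk^2\geq7\delta^2N^2$. For $\Psi$ in this space and $0\le n<N$, the function $(\mathcal D^n\Psi)(\cdot,0)$ lies in $H^0(3NK)$, which has dimension at most $6\delta^2N$. So there is a nonzero $\Psi$ for which all these $N$ functions vanish.

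Since $N<p$, the function $z\mapsto\Psi(z,g(z))$ vanishes to order at least $N$ at every point of $g^{-1}(0)$ outside $K$. It has $O(N+km)$ poles. If it is not identically zero, we conclude that $|g^{-1}(0)|\ll1+km/N\ll m^{2/3}$.

\subsubsection*{Non-vanishing}
Suppose that this function vanishes identically. Let $W\sim NK+k\Theta$ be the zero divisor of the section $\Psi$ on $Z\times A$. Some irreducible component $W_0$ of $W$ contains $Z_0$. The classes $W$, $K$ and $\Theta$ are nef. Differentiating local equations of $W_0$ along the foliation gives a section of $\mathcal O(W_0+K)|_{W_0}$, and this section vanishes on $Z_0$.

If the section is nonzero, then
\[
m\ll Z_0\cdot\Theta\le W_0\cdot(W_0+K)\cdot\Theta\le W\cdot(W+K)\cdot\Theta\ll Nk\le\varepsilon^3m .
\]
Here we used that the other components of $W$ meet $W_0$ properly, so that $W_0^2\cdot\Theta\le W_0\cdot W\cdot\Theta$. This is absurd for small $\varepsilon$.

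If the section is zero, a local equation of $W_0$ divides its derivative along the leaves. A leaf that is not contained in $W_0$ then meets it only with multiplicities divisible by $p$. For general $a$, we have $W_0\cdot Z_a\le W\cdot Z_a\ll\varepsilon m^{4/3}$, and this is less than $p$ for small $\varepsilon$. So the general leaf misses $W_0$. It follows that $W_0=\{(z,a):a-g(z)\in B\}$ for some curve $B\subset A$. For general $a$, we then get
\[
2\delta^2N=W\cdot(Z\times\{a\})\ge W_0\cdot(Z\times\{a\})=\varphi_*Z\cdot(a-B)\ge\delta m\,(\Theta\cdot B)\ge\delta m .
\]
This is again absurd, and the lemma is proved.\qed

\subsection{Proof of Lemma~\ref{lem:shear}}\label{apx:shear}
Write $R$ in Weierstrass form $y^2=f(x)=x^3+a_4(t)x+a_6(t)$, with $\deg a_i\le i$. Let $\sigma_1,\dots,\sigma_7$ be the independent sections $P_1,\dots,P_5,P_7,P_8$. They are disjoint from $P$, so $\sigma_i=(x_i(t),y_i(t))$ with polynomials of degrees at most $2$ and $3$. Below, we discard finitely many primes and, for each $p$, a bounded number of values of $t$.

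\subsubsection*{The Gauss--Manin connection}
The odd part of the first de Rham cohomology of the generic fiber, punctured at $0$ and at the $\pm\sigma_i$, has the $\Q(t)$-basis
\[
\omega_0=\frac{dx}y,\qquad\omega_1=\frac{x\,dx}y,\qquad\theta_i=\frac{y_i\,dx}{(x-x_i)y}\quad(1\le i\le7).
\]
Let $(\mathcal H,\nabla)$ be its direct sum with the trivial connection $\Q(t)\mathbf 1$. The span $\mathcal H_0$ of $\omega_0$ and $\omega_1$ is an irreducible subconnection, because $R$ is not isotrivial. The residues of $\theta_i$ are constant, so $\nabla\theta_i\in\mathcal H_0$.

Modulo $p$, let $\mathcal C(g(x)\,dx/y)\in\F_p(t)$ be the coefficient of $x^{p-1}$ in the expansion of $gf^{(p-1)/2}$ at $x=\infty$, and put $\mathcal C(\mathbf 1)=1$. We have $f^{(p-1)/2}=y^p/y$, and $y^p$ is killed by all derivations. Hence $\mathcal C$ vanishes on exact forms and turns $\nabla$ into $d/dt$, as in Manin's classical argument~\cite{Man}. Any given identity in $\mathcal H$ thus yields an identity in $\F_p(t)$ for all large $p$.

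The Hasse invariant $\mathcal C(\omega_0)$ is nonzero, since $R_{\F_p}$ is not isotrivial. Giving $t$ and $x$ the weights $1$ and $2$, we see that $\mathcal C(\omega_0)$ and $\mathcal C(\theta_i)$ are polynomials of degree at most $p$.

\begin{claim}\label{claim:descent}
There are elements $\xi_i\in\theta_i+\Q(t)\omega_0+\Q(t)\mathbf 1$, independent of $p$, such that $\mathcal C(\xi_i)$ vanishes at all but $O(1)$ of the non-shearing values $t_0\in\F_p$.
\end{claim}
\begin{proof}
Let $\tau_i$ be the translation by $\sigma_i$, and let $\mathbf e$ be the invariant vertical vector field dual to $\omega_0$. We lift $\partial/\partial t$ to a rational vector field $\mathbf v$ on $R$, whose only pole on the generic fiber is at the origin and has order at most one. This is possible because a line bundle of degree one has no $H^1$. The pole does occur, as $R$ is not isotrivial. Write
\[
d\tau_i(\mathbf v(z))=\mathbf v(z+\sigma_i)+\beta(z)\,\mathbf e .
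\]
The function $\beta$ has simple poles at $0$ and $-\sigma_i$, and no other poles. So $\beta=c+b\,(y-y_i)/(x-x_i)$, with $b,c\in\Q(t)$ and $b\ne0$. At the origin, we replace $\mathbf v$ by the lift of $\partial/\partial t$ that is tangent to $P$. This gives $\beta(0)$ and $\beta(-\sigma_i)$ values in $\Q(t)$.

Now specialize to $t_0\in\F_p$, and let $m$ be the order of $\sigma_i(t_0)$. The sum of $\beta$ over any orbit of $\tau_i$ is the slope of the section $m\sigma_i$ with respect to $P$. If $t_0$ is not shearing, this slope is zero. The sum of $\beta$ over all $\F_p$-points of the fiber then vanishes.

We compute this sum directly. The points $0$ and $\pm\sigma_i$ contribute the value of a fixed element of $\Q(t)$. The other points contribute
\[
\sum_{x\in\F_p\setminus\{x_i\}}\big(1+f(x)^{(p-1)/2}\big)\Big(c-\frac{by_i}{x-x_i}\Big).
\]
A polynomial of degree less than $2(p-1)$ sums over $\F_p$ to minus its coefficient of $x^{p-1}$. We apply this to $f^{(p-1)/2}$ and to its Euclidean quotient by $x-x_i$. Using $f(x_i)^{(p-1)/2}=1$ and $\sum_{x\ne x_i}1/(x-x_i)=0$, we find that the last sum equals
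\[
b\,\mathcal C(\theta_i)-c\,\mathcal C(\omega_0)-2c-\frac{b f'(x_i)}{2y_i}.
\]
Dividing by $b$ gives the claim.
\end{proof}

\subsubsection*{The auxiliary function}
All the $\nabla\xi_i$ and $\nabla^2\xi_i$ lie in $\mathcal H_0\oplus\Q(t)\mathbf 1$, which has dimension three. So there is a nonzero vector $(c_i)\in\Q(t)^7$ with $\sum c_i\nabla\xi_i=\sum c_i\nabla^2\xi_i=0$. For $\xi=\sum c_i\xi_i$, we obtain
\[
\nabla\xi=\sum c_i'\xi_i\qquad\text{and}\qquad\nabla^2\xi=\sum c_i''\xi_i .
\]
By Claim~\ref{claim:descent}, the function $\mathcal C(\xi)$ vanishes to order at least three at all but $O(1)$ non-shearing values. Its degree is at most $p+O(1)$. It remains to see that it is nonzero.

\subsubsection*{Non-vanishing}
Let $\mathcal M\subset\mathcal H$ be the subconnection generated by $\xi$, and suppose that $\mathcal M\cap\mathcal H_0=0$. Then $\mathcal M$ embeds in the trivial connection $\mathcal H/\mathcal H_0$, so it is spanned by horizontal vectors. One of them gives a horizontal class on the punctured fibers, with constant residues $\pm\rho_i$ at $\pm\sigma_i$ that are not all zero.

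Remove from $R(\mathbb C)$ the sections $0,\pm\sigma_i$ and enough fibers to obtain a fiber bundle over an affine curve. By the Leray spectral sequence, our class extends to the $H^1$ of this open surface. Its residues show that $\sum\rho_i([\sigma_i]-[-\sigma_i])$ lies in the span of the fiber components in $H^2(R(\mathbb C),\mathbb C)$. By the Shioda--Tate theorem, this contradicts the independence of the $\sigma_i$.

Since $\mathcal H_0$ is irreducible, it follows that $\omega_0\in\mathcal M$. So $\omega_0=\sum_k b_k\nabla^k\xi$ for some $b_k\in\Q(t)$. For large $p$, this expresses the nonzero function $\mathcal C(\omega_0)$ as a combination of derivatives of $\mathcal C(\xi)$. Hence $\mathcal C(\xi)\neq0$.\qed

\end{document}
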